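\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[textwidth=5.7in,textheight=9in,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{plain}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{aside}[theorem]{Aside}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\Qal}{\Q^{\mathrm{al}}}
\newcommand{\fm}{\mathfrak m}\newcommand{\fg}{\mathfrak g}\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}\newcommand{\fh}{\mathfrak h}\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}\newcommand{\sK}{\mathsf K}
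\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MT}{MT}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{The Tate and Mumford--Tate Conjectures\\ for Certain Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Mumford--Tate conjecture for all abelian varieties over number
fields except those whose Hodge group has a simple factor leaving room for a
smaller simple group acting by an exterior power or a spin representation.
Outside these exceptions, the Hodge and Tate conjectures for $A^r\times B^s$
are equivalent for every CM abelian variety $B$. This extends the
number-field part of a theorem of Milne to varieties that need not be simple
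or neat, with no condition on their reductions. The main step excludes, for
every abelian variety, tensor decompositions of the Tate module that are not
visible in the Hodge structure.
\end{abstract}

\tableofcontents

\bigskip
An abelian variety in characteristic zero is \emph{neat} if divisor classes
generate the Hodge classes on all its powers. The main theorem of Milne 2022
concerns a simple neat abelian variety $A$ over $\Qal$, with simple neat
reduction, and a CM elliptic curve $B$. From the algebraicity of certain Weil
classes it deduces the Hodge and Tate conjectures for the varieties
$A^r\times B^s$, and the Tate and standard conjectures for their reductions.
The statements about the reductions now hold for all abelian varieties, by the
Hodge conjecture for CM abelian varieties (OpenAI 2026a) and Milne 1999, 2002.
These advances do not cover the Tate conjecture over $\Qal$. Milne obtains
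that from the Mumford--Tate conjecture for $A$, which he takes to follow from
neatness. However, this implication is itself an open case of the
Mumford--Tate conjecture, already when $\End(A)=\Z$. We prove it outside an
explicit list of exceptions, and we dispense with neatness.

Let $V=H_1(A_\C,\Q)$, and let $\fm$ be the Lie algebra of the derived group of
the Mumford--Tate group $\MT(A)$. A \emph{piece} of $A$ is a pair $(\fs,W)$,
where $\fs$ is a simple ideal of $\fm\otimes\Qal$ and $W$ is a nontrivial
irreducible $\fs$-submodule of $V\otimes\Qal$. We regard $W$ as an
$\fm$-module through the projection to $\fs$. The piece is \emph{exceptional}
if $\fs$ has a proper simple subalgebra of classical type for which $W$ is
irreducible and minuscule, and which has the same invariant bilinear forms on
$W$ as $\fs$. Such a subalgebra cannot be all of $\mathfrak{sl}(W)$,
$\mathfrak{sp}(W)$, or $\mathfrak{so}(W)$. It therefore acts by an exterior
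power or a (half-)spin representation, and $\dim W$ is in the following table.
\begin{equation}\label{table}
\begin{array}{l|l|l}
W&\text{exterior power}&\text{spin}\\ \hline
\text{symplectic}&\binom{2k}{k},\ k\ge3\text{ odd}&2^j,\ j\ge5,\ j\equiv1,2\bmod4\\[2pt]
\text{orthogonal}&\binom{2k}{k},\ k\ge4\text{ even}&2^j,\ j\ge3,\ j\equiv0,3\bmod4\\[2pt]
\text{not self-dual}&\binom{a}{k},\ 2\le k<a/2&2^j,\ j\ge4\text{ even}
\end{array}
\end{equation}

\begin{theorem}\label{main}
Let $A$ be an abelian variety over $\Qal$ with no exceptional piece, and let
$B$ be any CM abelian variety over $\Qal$.
\begin{enumerate}[(a)]
\item The Mumford--Tate conjecture holds for $A\times B$ and every prime $\ell$.
\item For all $r,s\in\mathbb N$, the Tate conjecture holds for $A^r\times B^s$
if and only if the Hodge conjecture holds for $A_\C^r\times B_\C^s$.
\item If $A$ is neat, then the Tate conjecture holds for all powers of $A$.
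\item Suppose that $A$ is simple and neat, that $B$ is an elliptic curve, and
that $A\times B$ is not neat. If the Weil classes on the pair $(A\times B^m,Q)$
of Milne 2022, 1.10, are algebraic, then the Hodge and Tate conjectures hold
for all $A^r\times B^s$.
\end{enumerate}
\end{theorem}

Let $G_\ell$ be the connected $\ell$-adic monodromy group of $A$, and
$\fg_\ell$ the Lie algebra of its derived group. The main step is the next
theorem, which has no exceptions.

\begin{theorem}\label{simple}
Let $A$ be any abelian variety over $\Qal$. For all $\ell$ in a set of positive
density, the projection of $\fg_\ell$ to each simple ideal of
$\fm\otimes\Q_\ell$ is absolutely simple.
\end{theorem}

The closest earlier results are those of Pink 1998 and Vasiu 2008, together
with the theorem of Commelin 2019 on products. Pink and Vasiu list the groups
that could be $G_\ell$, and obtain the conjecture when only one remains. Two
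kinds of unwanted groups occur on such lists: tensor products, and simple
groups in nonstandard representations. Theorem \ref{simple} removes the first
kind, whatever the types of the factors. For instance, it excludes
$\mathfrak{sp}_6^3\subset\mathfrak{sp}_{216}$. It also excludes
$\mathfrak{sl}_3^2\subset\mathfrak{sl}_9$, which arises in the setting of
Milne's theorem; there we obtain unconditional cases of the Tate conjecture
with exotic classes (Example \ref{trigonal}). We have not been able to remove
the second kind, and so we fall short of the full Mumford--Tate conjecture. We
prove nothing new about the algebraicity of Weil classes.

Here is the idea. If two simple ideals of $\fg_\ell$ project nontrivially to
the same simple ideal, we use the first to construct many points isogenous to
a power of $A$ on a locally symmetric variety. The second supplies an
endomorphism of a single reduction of that power, and this endomorphism
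persists at all the points. A $p$-adic determinant then places the points on a
hypersurface of small degree, which Hodge theory forbids. The determinant
method is due to Bombieri and Pila (1989) and, $p$-adically, to Heath-Brown
(2002). The idea of strengthening it by passing to \'etale coverings is taken
from Ellenberg, Lawrence, and Venkatesh (2023). Our zero estimate follows the
pattern of those for group varieties in Masser and W\"ustholz 1981 and
Philippon 1986.

Throughout, $\Qal$ is the algebraic closure of $\Q$ in $\C$, and $h$ is the
homomorphism defining the Hodge structure on $V$. The letters $c$ and $C$
denote positive constants, which may change from line to line.

\section{Characteristic zero}

\subsection{The $\ell$-adic monodromy groups}

\begin{plain}\label{known}
Choose a model of $A$ over a number field $K$ so large that, for every $\ell$,
the Zariski closure $G_\ell$ of the image of $\Gal(\Qal/K)$ in $\GL(V_\ell)$
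is connected. The Mumford--Tate conjecture asserts that
$G_\ell=\MT(A)_{\Q_\ell}$. We use the following theorems. The first two hold
over any finitely generated subfield of $\C$.
\begin{enumerate}[(a)]
\item $G_\ell\subset\MT(A)_{\Q_\ell}$ (Deligne 1982).
\item $G_\ell$ is reductive, with commutant $\End(A)\otimes\Q_\ell$ (Faltings
1983; Faltings and W\"ustholz 1984, VI).
\item $G_\ell$ and $\MT(A)_{\Q_\ell}$ have the same connected centre (Vasiu
2008, 1.3.1).
\item The simple ideals of $\fg_\ell\otimes\Q_\ell^{\mathrm{al}}$ are of
classical type, and their nontrivial irreducible representations occurring in
$V$ are minuscule (Pink 1998, 5.11).
\item Each Galois conjugate of the conjugacy class of the Hodge cocharacter
$\mu$ of $\MT(A)$ contains a cocharacter of $G_\ell$ over
$\Q_\ell^{\mathrm{al}}$. Indeed, the Hodge--Tate cocharacters for the various
embeddings of $K$ lie in $G_\ell$ (Sen 1973) and represent these classes
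(Blasius 1994).
\item There is a place $v$ of good reduction, of residue characteristic $p$,
whose Frobenius endomorphism $\pi$ generates a subtorus $T_v$ of
$\Q[\pi]^\times$ that becomes a maximal torus of $G_\ell$ for every
$\ell\ne p$ (Serre; see Chi 1992, \S3).
\item If the conjecture holds for one $\ell$, it holds for all (Larsen and Pink
1995, 4.3).
\end{enumerate}
\end{plain}

\subsection{Faltings's theorem up to twist}

The next proposition rests on the construction in Deligne 1979, 2.3.10. Vasiu
and Commelin use that construction for similar purposes. Fix an embedding
$\Qal\to\Q_\ell^{\mathrm{al}}$.

\begin{proposition}\label{twist}
Let $(\fs,W_1)$ be a piece of $A$, and let $W_2$ be any irreducible
$\fm\otimes\Qal$-module. If $W_1$ and $W_2$ are isomorphic as
$\fg_\ell$-modules over $\Q_\ell^{\mathrm{al}}$, then they are isomorphic as
$\fm$-modules.
\end{proposition}

\begin{proof}
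Complex conjugation acts on the Dynkin diagram of $\fm$ as the opposition
involution, and every Brauer class is split by a cyclotomic extension. Hence
both modules have models over a Galois CM field $L$, which we again denote by
$W_i$. Let $\mu'\in\fm_\C$ be the component of $d\mu$ in the derived algebra;
then $\overline{\mu'}=-\mu'$.

For each $\tau\colon L\to\C$, the module $W_{1,\tau}=W_1\otimes_\tau\C$ is a
tensor factor of an irreducible constituent of $V_\C$. Thus $\mu'$ either
kills it or has two eigenvalues on it, differing by $1$. By \ref{known}(c,e),
$\mu'$ has the same eigenvalues and multiplicities on $W_{2,\tau}$. When there
are two eigenvalues, give the upper eigenspace type $(-1,0)$ and the lower one
type $(0,-1)$. From each remaining pair $\{\tau,\bar\tau\}$ choose one member
$\tau$, the same for $i=1,2$, and give $W_{i,\tau}$ type $(-1,0)$ and
$W_{i,\bar\tau}$ type $(0,-1)$. This makes $W_i$ a rational Hodge structure.
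It is polarizable because $\Ad h(\sqrt{-1})$ is a Cartan involution of
$\fm_\R$ and $L$ is a CM field. So $W_i=H_1(A_i,\Q)$ for a complex abelian
variety $A_i$ with an action of $L$.

The Hodge structure on $\End_L(W_i)$ is the one defined by $h$ through the
action of $\MT(A)^{\mathrm{ad}}$. Apply \ref{known}(a) to
$A\times A_1\times A_2$ over a large finitely generated field. It shows that
the projective Galois representation on
$W_i\otimes_L\Q_\ell^{\mathrm{al}}$ is induced by that of $G_\ell$. By
hypothesis and \ref{known}(c), the two linear representations therefore differ
by a character $\chi$. The determinants $\det_LW_1$ and $\det_LW_2$ have rank
one over $L$ and the same Hodge types, and so they are isomorphic. Hence
$\chi$ has finite order, again by \ref{known}(a).

Faltings's theorem now gives a nonzero Hodge class $\phi\in\Hom_L(W_1,W_2)$.
The Hodge grading on this space is the grading by the eigenvalues of $\mu'$,
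and so $\mu'\phi=0$. The annihilator of $\phi$ in $\fm$ is an algebraic
subalgebra, defined over $\Q$, whose complexification contains $\mu'$. By the
minimality of $\MT(A)$ it is $\fm$. Thus $\phi$ is an isomorphism of
$\fm$-modules.
\end{proof}

\subsection{A family through a power of $A$}

\begin{plain}\label{family}
Let $E$ be a totally real number field such that the simple ideals of the
$E$-algebra $\fm\otimes E$ are absolutely simple, and let $\fn$ be one of them.
Then $\fn=\fh\otimes_FE$, where $\fh$ is a simple ideal of $\fm$ and
$F\subset E$ is its centroid. Let $N$ be the simply connected group over $\Q$
with Lie algebra $\fn$. Let $\ell$ be a prime that splits completely in $E$,
let $\lambda\mid\ell$, and let $N_\lambda$ be the corresponding factor of
$N(\Q_\ell)$.

The group $N$ acts on $V\otimes E$, preserving the product of a polarization
of $V$ with the trace form of $E$. A self-dual lattice
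$\Lambda\subset V\otimes E$ defines a principally polarized abelian variety
$A'$, isogenous to $A^{[E:\Q]}$. We assume that its dimension $g$ is at least
$2$. As $h$ normalizes $N$, the orbit $\cD=N(\R)h$ is a hermitian symmetric
subdomain of the Siegel space. Its dimension $m$ is positive, because $h$ acts
nontrivially on $\fh$.

Fix $n_0\ge3$ prime to $\ell$. For $j\geq1$, let $\cX_j$ be the moduli scheme
over $\Z[1/n_0\ell]$ of principally polarized abelian varieties of dimension
$g$ with a symplectic similitude from $\Lambda/n_0\ell^j\Lambda$ to their
$n_0\ell^j$-torsion. Put $\cX=\cX_1$. The covering $\cX_j\to\cX$ is a torsor
under an $\ell$-group. The Hodge line bundle $\omega$ extends to an ample
bundle on the minimal compactification $\cX^*$, and every section of
$\omega^k$ on $\cX$ extends to $\cX^*$ (Faltings and Chai 1990, V).

Choose a compact open subgroup $\sK=P_0\times\sK^\lambda$ of $N(\mathbb A_f)$,
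with $P_0\subset N_\lambda$, that stabilizes $\Lambda$ and acts trivially on
$\Lambda/n_0\ell\Lambda$. We take $\sK^\lambda$ so small that
$\Gamma=N(\Q)\cap\sK^\lambda$ is torsion-free. By strong approximation, the
varieties $N(\Q)\backslash\cD\times N(\mathbb A_f)/\sK'$ are connected for all
open $\sK'\subset\sK$. For an open subgroup $P\subset P_0$, the variety of
level $P\times\sK^\lambda$ is
\[
Y(P)=\Gamma\backslash(\cD\times N_\lambda/P).
\]
Put $Y=Y(P_0)$. There is a finite unramified morphism $Y\to\cX_\C$ sending
$[h,1]$ to $A'$. Its image is defined over $\Qal$, because the orbit $N(\Q)h$
gives a dense set of algebraic points. As $Y$ is \'etale over the
normalization of the image, $Y\to\cX$ is also defined over $\Qal$.

A \emph{form of weight $D$} on $Y(P)$ is a section of $\omega^D$ that is
integral over the graded ring of Siegel modular forms of all levels. Right
translation by an element of $N_\lambda$ takes forms to forms. Forms extend to
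the normalization of $\cX^*_\C$ in $Y(P)$, on which $\omega$ is ample. We take
degrees with respect to $\omega$. The degree of a subvariety equals its volume
for the Chern form of $\omega$, which is an invariant K\"ahler form on $\cD$
(Koll\'ar 1985, \S5). In dimension $0$, volume means cardinality.
\end{plain}

\subsection{A zero estimate}

For $u\in N_\lambda$, the map $z\mapsto[z,u]\colon\cD\to Y(P)$ is a covering.
Let $S$ be an irreducible component of the inverse image of a closed algebraic
subset under one of these maps, and let $\Theta$ be the stabilizer of $S$ in
$\Gamma$. Any two of these quotients of $\cD$ have a common finite covering.
Thus, for all $u$ and $P$, the image $Z(u,P)$ of $S\times\{u\}$ in $Y(P)$ is a
closed algebraic subvariety, and
\begin{equation}\label{deg}
\deg Z(u,P)=\vol\big((\Theta\cap uPu^{-1})\backslash S\big).
\end{equation}

\begin{lemma}\label{stab}
Suppose that $h\in S\ne\cD$. Then $\Theta$ is relatively compact in
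$N_\lambda$, and $\vol(\Theta\backslash S)\ge c$ with $c$ independent of $S$.
\end{lemma}

\begin{proof}
If $S=\{h\}$, then $\Theta$ commutes with $\MT(A)$ and with $E$, and hence with
$\fn$. It is therefore finite, and so trivial.

Suppose that $\dim S>0$. The group $\Theta_0=\Theta\cap P_0$ is the monodromy
group of the smooth locus of $Z(1,P_0)$. Let $\fn'\subset\fn$ be the Lie
algebra of its Zariski closure over $\Q$. By the theorem of the fixed part,
$\fn'\ne0$. It is stable under the Mumford--Tate group of a very general point
of $S$ (Andr\'e 1992, Theorem 1). By continuity it is stable under $h$, and
hence under $\MT(A)$. The $\Q$-algebra generated by $\operatorname{ad}\fh$ is
$\End_F(\fh)$, and so $\fn'=\fh\otimes_FE'$ for an $F$-subspace $E'$ of $E$.
Because $\fn'$ is a nonzero subalgebra, $E'$ is a subfield. The group $\Theta$
commensurates $\Theta_0$, and so normalizes $\fn'$.

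Suppose that $E'\ne E$. In an $F$-basis of $\fh$, the matrices $\Ad\gamma$,
$\gamma\in\Theta$, have entries in $E'$. Since $\ell$ splits completely, there
is a place $\lambda'\ne\lambda$ of $E$ agreeing with $\lambda$ on $E'$. The
entries are bounded at $\lambda'$ by the definition of $\Gamma$, and hence
bounded at $\lambda$. So $\Theta$ is relatively compact in $N_\lambda$.

Suppose that $E'=E$. Then $\Theta$ is Zariski dense in $N$, and so the Lie
algebra of its closure in $\Aut(\cD)$ is an ideal. If this ideal is nonzero,
$S$ is stable under a noncompact simple factor $N_1$ of $N(\R)$. The closed
set $(\Gamma\cap P_0)S$ is then stable under $(\Gamma\cap P_0)N_1$, which is
dense in $N(\R)$ by strong approximation. This contradicts $S\ne\cD$. Hence
$\Theta$ acts properly discontinuously on $\cD$, and freely because it is
torsion-free. Now $\Theta_0\backslash S$ has finite volume by \eqref{deg},
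and $\Theta\backslash S$ has positive volume. So $\Theta_0$ has finite index
in $\Theta$, and again $\Theta$ is relatively compact.

The group $N_\lambda$ has only finitely many conjugacy classes of maximal
compact subgroups. Hence $[\Theta:\Theta\cap uP_0u^{-1}]\le C$ for some $u$.
As $\deg Z(u,P_0)\ge1$, the last assertion follows from \eqref{deg}.
\end{proof}

Let $\xi$ be a nonzero nilpotent element of $\fn\otimes_EE_\lambda$, scaled so
that $\exp(a\xi)\in P_0$ if and only if $a\in\Z_\ell$. For $R\in\mathbb N$,
let $U_R$ be the group $\exp(\ell^{-R}\Z_\ell\,\xi)$.

\begin{theorem}\label{zero}
Let $f$ be a nonzero form of weight $D\ge1$ on $Y$. If $f$ vanishes at $[h,u]$
for all $u\in U_R$, then $R\le C(1+\log D)$, with $C$ independent of $f$.
\end{theorem}

\begin{proof}
For $1\le i\le R$, let $P_i=\bigcap_{u\in U_i}uP_0u^{-1}$. This group contains
a congruence subgroup of level at most $\ell^{Ci}$, and so
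$\deg Y(P_i)\le\ell^{Ci}$. Let $Z_i\subset Y(P_i)$ be the common zero set of
the forms $y\mapsto f(yu)$, $u\in U_i$. By B\'ezout's inequality, the degrees
of its irreducible components of a given dimension add up to at most
$D^m\ell^{Ci}$.

The set $Z_i$ contains $[h,u]$ for all $u\in U_R$. Let $d_i$ be the largest of
its local dimensions at these points. The sequence $d_i$ is nonincreasing, and
$0\le d_i\le m-1$. We claim that, if $i<i'\le R$ and $d_i=d_{i'}$, then
\begin{equation}\label{jump}
c\,\ell^{i'}\le D^m\ell^{Ci}.
\end{equation}

Choose $u_0\in U_R$ at which $d_{i'}$ is attained. The inverse image of
$Z_{i'}$ under $z\mapsto[z,u_0]$ has a component $S$ through $h$ of dimension
$d_{i'}$. For every $u\in u_0U_{i'}$, the variety $Z(u,P_i)$ lies in $Z_i$,
passes through $[h,u]$, and has dimension $d_i$. It is therefore a component
of $Z_i$. Two such components coincide exactly when the double cosets
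$\Theta uP_i$ coincide, and by \eqref{deg}
\[
\deg Z(u,P_i)=\vol(\Theta\backslash S)\cdot\#(\Theta uP_i/P_i).
\]
By Lemma \ref{stab}, the degrees of these components add up to at least
$c\cdot\#(u_0U_{i'}P_i/P_i)\ge c\,\ell^{i'}$. This proves \eqref{jump}.

There is an integer $C_1$ such that \eqref{jump} is false whenever
$i\ge1+\log_\ell D$ and $i'=C_1i$. Let $i_0=\lceil1+\log_\ell D\rceil$. If
$C_1^mi_0\le R$, then $d_i$ takes $m+1$ distinct values at
$i_0,C_1i_0,\dots,C_1^mi_0$, which is impossible.
\end{proof}

\section{Characteristic $p$}

\subsection{An endomorphism of the reduction}

\begin{plain}\label{choice}
Fix $v$ as in \ref{known}(f) and a place $w_0$ of $\Qal$ above it, with residue
field $\F$. Let $A_0$ be the reduction of $A$ at $w_0$, and identify $V_\ell$
with its rational Tate module. Choose a Galois CM field $L$ that contains the
eigenvalues of $\pi$ and whose maximal totally real subfield $E$ is as in
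\ref{family}. Let $\ell\ne p$ split completely in $L$. Fix an embedding
$L\to\Q_\ell$, and let $\lambda$ be the place of $E$ that it induces. The
torus $T_v$ splits over $\Q_\ell$. Thus $\fg_\ell$ is split, and its simple
ideals are absolutely simple.
\end{plain}

\begin{proposition}\label{beta}
For every simple ideal $\fa$ of $\fg_\ell$, there is a
$\beta\in\End(A_0)\otimes E$ that acts on the $\lambda$-component of
$V_\ell\otimes E$ as a nonzero element of $\fa$.
\end{proposition}

\begin{proof}
Let $\nu$ be a coroot of $\fa$ relative to $T_v$. It is defined over $L$, and so
$d\nu\in\Q[\pi]\otimes L$. The characters of $T_v$ are generated by the
eigenvalues $\alpha$ of $\pi$. For each of them, $\alpha\bar\alpha$ is the
multiplier of the polarization, which is trivial on coroots. Hence
$\bar\nu=-\nu$. Take $\beta=\delta\,d\nu$, where $\delta\in L^\times$ and
$\bar\delta=-\delta$.
\end{proof}

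\subsection{Level structures in which an endomorphism has a given matrix}

Assume that $p\nmid n_0$, and fix $\kappa>0$. Call an endomorphism $\alpha$ of a
principally polarized abelian variety \emph{bounded} if
$\Tr(\alpha\alpha^\dagger)\le\kappa$, where $\dagger$ is the Rosati involution.

\begin{lemma}\label{strata}
There are a finite partition of $\cX_\F$ into locally closed subsets $Z$ and a
constant $C$ with the following property. For $j\ge1$ and
$b\in\End(\Lambda/\ell^j\Lambda)$, let $Z_j(b)$ be the set of points of $\cX_j$
over $Z$ at which some bounded endomorphism has matrix $b$. Then $Z_j(b)$ is
open and closed in the inverse image of $Z$. If $\Pi$ is a subgroup of the
group of $\cX_j\to\cX$, then every $\Pi$-orbit contains at most
$C\,\#\Pi/\#(\Ad(\Pi)b)$ points of $Z_j(b)$.
\end{lemma}

\begin{proof}
The scheme of endomorphisms of the universal abelian scheme is unramified over
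$\cX_\F$. The bounded endomorphisms form an open and closed subscheme, which
is of finite type because their graphs have bounded degree. Choose the
partition so that this subscheme is finite \'etale, of degree at most $C$,
over each reduced $Z$. The matrix of an endomorphism is locally constant,
which gives the first assertion. In a $\Pi$-orbit, the level structures in
which a given endomorphism has matrix $b$ form at most one coset of the
centralizer of $b$ in $\Pi$. This gives the second.
\end{proof}

\subsection{Sections on a finite covering}

\begin{lemma}\label{grid}
Let $D$ be an integral variety over $\F$, and let $D\to\mathbb P^m$ be finite
and surjective of degree $e$. Then $\dim H^0(D,\mathcal O(k))\le e(k+1)^m$.
\end{lemma}

\begin{proof}
Choose a grid $I_1\times\dots\times I_m\subset\mathbb A^m(\F)$, with
$\#I_i=k+1$, in the open set over which the morphism is flat. Vanishing on the
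scheme-theoretic fibres over the grid imposes at most $e(k+1)^m$ linear
conditions on a section $s$. If they hold, the norm of $s$ is a polynomial of
degree at most $ke$ with multiplicity at least $e$ at each point of the grid.
For a nonzero polynomial of that degree, the multiplicities on the grid add up
to at most $ke(k+1)^{m-1}$ (the Schwartz--Zippel lemma with multiplicities;
Dvir et al.\ 2013, \S2). So the norm is zero, and $s=0$.
\end{proof}

\section{Mixed characteristic}

\begin{theorem}\label{key}
Let $\ell$ be as in \ref{choice}, and let $\fs$ be a simple ideal of
$\fm\otimes\Q_\ell$. At most one simple ideal of $\fg_\ell$ has nonzero
projection to $\fs$.
\end{theorem}

The proof requires one more lemma.

\subsection{Sections that are small along part of the special fibre}

Let $O$ be a complete discrete valuation ring of characteristic zero with
residue field $\F$ and uniformizer $\varpi$. Let $\bar O$ be its integral
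closure in an algebraic closure of its field of fractions. Let $\cY^*$ be a
normal integral projective flat $O$-scheme of relative dimension $m$, with a
line bundle $\omega$ and a dense open subscheme $\cY$. Let $I$ be a coherent
ideal containing $\varpi$, and let $Z\subset\cY$ be an open subset of its zero
set. For a point $z$ with values in $\bar O$, the absolute values $|s(z)|$ of
a section and $|I(z)|$ of the ideal are defined using local generators.

\begin{lemma}\label{small}
There is a constant $C$ with the following property. Let $\cY'\to\cY$ be a
finite \'etale covering whose monodromy group is an $\ell$-group, $\ell\ne p$.
Let $Z'$ be an open and closed subset of the inverse image of $Z$, with at
most $e$ points in each geometric fibre. Let $k,t\ge1$, and let $H$ be the
module of sections of $\omega^k$ on the normalization of $\cY^*$ in $\cY'$.
Then $H$ has a submodule $H'$ of colength at most $Ce(k+t)^{m+1}$ such that
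\[
|s(z)|\le|I(z)|^t
\]
for all $s\in H'$ and all $z\in\cY'(\bar O)$ reducing into $Z'$.
\end{lemma}

\begin{proof}
Blow up $I$ and $\cY^*\smallsetminus\cY$, and apply de Jong 1996, 6.5. We
obtain a projective alteration $\cW\to\cY^*$, with $\cW$ regular, on which $I$
and the boundary pull back to divisors supported on one strict normal
crossings divisor. Let $D_i$ run over the components of the divisor of $I$
that meet the inverse image of $Z$, and let $a_i$ be their multiplicities.
They are smooth projective varieties of dimension $m$ over $\F$, and none is a
component of the boundary. These data do not depend on $\cY'$.

Let $\cW'$ be the normalization of $\cW$ in the pullback of $\cY'$. It is
\'etale away from the boundary and tamely ramified along it. By Abhyankar's
lemma (SGA~1, XIII, \S5), it is \'etale locally a disjoint union of quotients,
by $\ell$-groups, of coverings obtained by extracting roots of the equations
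of the boundary components. An equation of $D_i$ belongs to the same regular
system of parameters. Hence the scheme-theoretic inverse image of $D_i$ in
$\cW'$ is normal, and its irreducible components are disjoint. Let $D_i'$ be
the union of those whose generic points map into $Z'$. Then $D'_i$ has degree
at most $e$ over $D_i$. It is a Cartier divisor, and its conormal bundle is the
pullback of $\mathcal O(-D_i)$.

Let $H_i(r)\subset H$ consist of the sections vanishing to order at least $r$
along $D_i'$. Then
\[
H_i(r)/H_i(r+1)\hookrightarrow H^0\big(D_i',\omega^k(-rD_i)\big).
\]
Fix a finite morphism $D_i\to\mathbb P^m$. On $D_i$, the bundle
$\omega^k(-rD_i)$ embeds in $\mathcal O(C(k+r))$. By Lemma \ref{grid}, the
space on the right therefore has dimension at most $Ce(k+r)^m$. So
$H'=\bigcap_iH_i(ta_i)$ has the stated colength.

Let $z$ reduce into $Z'$. By properness it lifts to $\cW'(\bar O)$, and $\cW'$
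is regular at its reduction. Consider a component of the divisor of $I$ on
$\cW'$ through that reduction. Its part lying over $Z$ is open, irreducible,
and meets the inverse image of $Z'$, and so it maps into $Z'$. Thus the
component belongs to some $D_i'$. It follows that every $s\in H'$ lies in
$I^t\omega^k$ near the reduction of $z$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Suppose that two distinct simple ideals $\fa_1,\fa_2$ of $\fg_\ell$ project
nontrivially, and hence injectively, to $\fs$. Let $\fn$ be the simple ideal of
$\fm\otimes E$ with $\fn\otimes_EE_\lambda=\fs$, and make the construction
\ref{family} with $p\nmid n_0$. Let $\xi$ be the projection to $\fs$ of a
nonzero nilpotent element of $\fa_1$, scaled as in Theorem \ref{zero}. It
commutes with $\fa_2$.

Apply Proposition \ref{beta} to $\fa_2$, and multiply $\beta$ by an integer so
that it is an endomorphism of the reduction of $A'$. Put
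$\kappa=\Tr(\beta\beta^\dagger)$, and let $b\in\End(\Lambda\otimes\Z_\ell)$ be
the matrix of $\beta$. Enlarge $K$, keeping $w_0$ and $\beta$, so that $A'$,
its isogeny with a power of $A$, the morphism $Y\to\cX$, and the point
$y_0=[h,1]$ are defined over $K$. Let $\rho$ be the Galois representation on
$\Lambda\otimes\Z_\ell$. For $\sigma\in\Gal(\Qal/K)$, the endomorphism
$b_\sigma=\rho(\sigma)^{-1}b\rho(\sigma)$ is $E$-linear, and its
$\lambda$-component again lies in $\fa_2$. Therefore
\begin{equation}\label{commute}
b_\sigma\text{ commutes with }U_R\text{ for all }\sigma\text{ and all }R.
\end{equation}

Let $R$ be a large integer. Put $t=R^2$, and let $j$ be the least integer with
$\ell^j\ge R^{2m+3}$; thus $j\le C\log R$. From now on, constants are
independent of $R$ and $\sigma$.

Let $\Pi$ be the image of $\sK$ in $\GL(\Lambda/\ell^j\Lambda)$, and let
$n=\#\Pi\le\ell^{Cj}$. The kernel of $\sK\to\Pi$ defines a connected covering
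$Y_j\to Y$ with group $\Pi$, which is a component of $Y\times_\cX\cX_j$. Let
$\Sigma\subset Y_j(\Qal)$ be the set of points $[h,u]$, $u\in U_R$. The
projection of the $\lambda$-component of $b$ to $\fs$ is nonzero. So the orbit
$\Ad(P_0)b$ is an $\ell$-adic manifold of dimension at least $2$, and
\begin{equation}\label{orbit}
\#\big(\Ad(\Pi)(b\bmod\ell^j)\big)\ge c\,\ell^{2j}.
\end{equation}

\smallskip\noindent\emph{Step 1: $n$ independent sections of small weight.}
Let $\mathcal L$ be the line bundle on the universal abelian scheme over $\cX$
obtained by restricting the Poincar\'e bundle to the graph of the
polarization. Fix an immersion $\iota$ of the universal abelian scheme into a
projective space over $\Z[1/n_0\ell]$, such that $\iota^*\mathcal O(1)$ is a
product of positive powers of $\mathcal L$ and $\omega$. A basis of $\Lambda$
gives sections $x_{i,\alpha}$ of order $\ell^i$ over $\cX_j$, for $1\le i\le j$
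and $1\le\alpha\le2g$. Put $a=\ell^{4g^2}$, and consider the monomials that
are homogeneous of degree $a$ in the coordinates of each
$\iota(x_{i,\alpha})$. They are sections of $\omega^k\otimes\mathcal T$, where
$k\le Cj$. The line bundle $\mathcal T$ is a product of the
$x_{i,\alpha}^*\mathcal L$, and so $\mathcal T^{\ell^j}$ is trivial.

The span of these monomials restricts onto all sections over any one fibre of
$Y_j\to Y$. To see this, fix a point $y$ of the fibre. For $2\le i\le j$, fewer
than $a$ points of level $\ell^i$ agree with $y$ at level $\ell^{i-1}$ but not
at level $\ell^i$. Each is separated from $y$ by a linear form in the
coordinates of some $\iota(x_{i,\alpha})$. Multiply all these linear forms
together, and complete the degrees with linear forms not vanishing at $y$. The
product vanishes at every point of the fibre except $y$. Hence there are $n$
monomials $s_1,\dots,s_n$ that are linearly independent on $Y_j$.

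\smallskip\noindent\emph{Step 2: heights.}
We claim that a nontrivial linear combination of $s_1,\dots,s_n$ vanishes on
$\Sigma$. If not, there are $z_1,\dots,z_n\in\Sigma$ such that
$\Delta=\det(s_r(z_{r'}))\ne0$, the values being computed from chosen
homogeneous coordinates. For each place $w$ of a finite extension of $K$
containing these coordinates, put
\[
\delta_w=|\Delta|_w\Big/\prod_{r,i,\alpha}\|\iota(x_{i,\alpha}(z_r))\|_w^{a},
\]
where $\|\cdot\|_w$ is the maximum norm. Then $\delta_w\le1$ if $w$ is finite
and $\delta_w\le n!$ if $w$ is infinite.The abelian variety at $z_r$ is related to $A'$ by an isogeny of degree at
most $\ell^{CR}$. Its stable Faltings height is thus at most $CR$, and so is
the height of the corresponding point of $\cX$ (Faltings 1983, \S\S3--4). On
the universal abelian scheme, the Weil and N\'eron--Tate heights differ by at
most a constant times one plus the height of the base point (Silverman--Tate;
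see Dimitrov, Gao, and Habegger 2021, Theorem A.1). So each torsion point
$\iota(x_{i,\alpha}(z_r))$ has absolute logarithmic height at most $CR$. Let
$d_w$ denote the local degree at $w$ divided by the global degree. The product
formula gives
\begin{equation}\label{lower}
\sum_{w\,\mid\,w_0|_K}d_w\log\delta_w\ \ge\ -CnjR-\log n!\ \ge\ -CnR\log R.
\end{equation}

\smallskip\noindent\emph{Step 3: the $p$-adic estimate.}
Each place in \eqref{lower} has the form $w_0\circ\sigma$ with
$\sigma\in\Gal(\Qal/K)$. So we have to estimate, at $w_0$, the determinant
formed with the points $\sigma z_r$.

Let $O$ be the ring of integers in the completed maximal unramified extension
of $K_{w_0}$. Let $\cY^*$ be the normalization of $\cX^*_O$ in $Y$, and let
$\cY$ be the inverse image of $\cX_O$. The prime-to-$p$ torsion of $A'$ is
rational over $O$. Hence every connected component of the normal scheme
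$\cY\times_\cX\cX_j$ has an $O$-point above $y_0$, and so has geometrically
connected generic fibre. In particular $\sigma Y_j=Y_j\cdot\rho(\sigma)$ is
the generic fibre of a component $\cY_j$. The fibres of $\cY_j\to\cY$ are
orbits of $\rho(\sigma)^{-1}\Pi\rho(\sigma)$.

Let $z=\sigma[h,u]$ with $u\in U_R$. Its image in $\cX_j$ is the translate of
$A'$, with its standard level structure, by $\rho(\sigma)u$. This is an
abelian variety related to $A'$ by an $\ell$-power quasi-isogeny that respects
the polarizations. Two things follow.
\begin{enumerate}[(i)]
\item The image of $z$ in $\cX$ is defined over $O$ itself, and
$z\in\cY_j(\bar O)$.
\item The element $\beta$ defines a bounded endomorphism of the reduction of
$z$, with matrix $b_\sigma$. Indeed, its matrix at $\ell$ is
$u^{-1}b_\sigma u$, which equals $b_\sigma$ by \eqref{commute} and so is
integral. At all other primes, including $p$, the quasi-isogeny is invertible.
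\end{enumerate}

Let $\cY'\to\cY_j$ be the pullback of a $\mu_{\ell^j}$-torsor over $\cX_j$ that
trivializes $\mathcal T$. Then $\cY'\to\cY$ has an $\ell$-group as its
monodromy group. On $\cY'$ the $s_r$ are sections of $\omega^k$. They come from
a finite \'etale covering of $\cX_O$, and the coefficients of their
characteristic polynomials extend to $\cX^*_O$. Hence they extend to the
normalization of $\cY^*$ in $\cY'$.

For each stratum $Z$ of Lemma \ref{strata}, apply Lemma \ref{small} to the
inverse images of $Z$ and $Z_j(b_\sigma)$. For $I$ we take the pullback of the
ideal of the closure of $Z$ in $\cX^*_O$. By Lemma \ref{strata} and
\eqref{orbit}, we may take
\[
e=\ell^j\cdot Cn\ell^{-2j}=Cn\ell^{-j}.
\]
Let $H'$ be the intersection of the finitely many submodules obtained. For
large $R$, its colength is at most
\[
Cn\ell^{-j}(k+t)^{m+1}\le Cn/R\le n/2.
\]
Lift the points $\sigma z_r$ to $\cY'(\bar O)$. By (ii), each reduces into one
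of the sets $Z_j(b_\sigma)$. By (i), the corresponding ideal satisfies
$|I(\sigma z_r)|\le|\varpi|$. Thus $|s(\sigma z_r)|\le|\varpi|^t$ for all
$s\in H'$ and all $r$.

The kernel of the map $O^n\to H/H'$ defined by $s_1,\dots,s_n$ has colength at
most $n/2$. By the theory of elementary divisors, it contains at least $n/2$
members of some basis of $O^n$. Computing the determinant in this basis, we
find
\[
\delta_w\le|\varpi|^{tn/2}.
\]
This holds for every place in \eqref{lower}, and the sum of their weights
$d_w$ is a positive constant. Hence $cnR^2\le CnR\log R$, which is false for
large $R$. This proves the claim of Step 2.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $s$ be a nontrivial combination of $s_1,\dots,s_n$ vanishing on $\Sigma$.
Then $s^{\ell^j}$ is the restriction of a Siegel modular form, and it is
nonzero on the connected variety $Y_j$. Its norm to $Y$ is a nonzero form of
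weight $D=k\ell^jn\le R^C$ that vanishes at $[h,u]$ for all $u\in U_R$. Theorem
\ref{zero} gives $R\le C\log R$, which is false for large $R$. \qed

\subsection{Proof of Theorems \ref{main} and \ref{simple}}

Let $\ell$ be as in \ref{choice}; these primes have positive density. We work
over $\Q_\ell^{\mathrm{al}}$. By \ref{known}(a,b), the reductive groups
$G_\ell\subset\MT(A)$ have the same commutant on $V$, and so the same
submodules. An irreducible submodule is a tensor product of irreducible
modules for the simple ideals of $\fm$. Hence $\fg_\ell$ acts irreducibly on
$W$ for every piece $(\fs,W)$. In particular its projection $\fs'$ to $\fs$ is
nonzero, and Theorem \ref{key} shows that $\fs'$ is simple. This proves
Theorem \ref{simple}.

Let $\fa$ be the simple ideal of $\fg_\ell$ mapping onto $\fs'$, and consider
an irreducible submodule of $V$ having $W$ as a tensor factor. A tensor
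product of two nontrivial irreducible modules for a simple Lie algebra is
reducible. As $\fg_\ell$ acts on each tensor factor through a single simple
ideal, $\fa$ must act trivially on the other factors. Thus $W$ occurs in $V$
as an $\fa$-module. By \ref{known}(d), $\fs'$ is classical and $W$ is
minuscule for it. Proposition \ref{twist}, with $W_2=W^\vee$, shows that $W$
is self-dual for $\fs'$ only if it is so for $\fs$. By Schur's lemma, the two
algebras have the same invariant bilinear forms on $W$.

Suppose now that no piece is exceptional. Then $\fs'=\fs$ for every $\fs$. If
the projections of $\fg_\ell$ onto two ideals $\fs_1,\fs_2$ have the same
kernel, they identify $\fs_1$ with $\fs_2$. Transport a piece $W_1$ of $\fs_1$
to a module $W_2$ for $\fs_2$. Proposition \ref{twist} shows that
$W_1\cong W_2$ as $\fm$-modules, and so $\fs_1=\fs_2$. Hence distinct simple
ideals of $\fm$ come from distinct simple ideals of $\fg_\ell$, and
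$\fg_\ell=\fm\otimes\Q_\ell$.

Replacing $A$ by $A\times B$ changes neither $\fm$ nor $\fg_\ell$. Part (a) of
Theorem \ref{main} therefore follows from \ref{known}(c,g). It implies that
the Tate classes on $A^r\times B^s$ are the $\Q_\ell$-span of the Hodge
classes, which gives (b) and (c). Under the hypotheses of (d), the Hodge
conjecture holds for the powers of $A\times B$ (Milne 2022, 1.8, 1.10), and so
(d) follows from (b). \qed

\begin{aside}
The argument needs a nontrivial unipotent subgroup commuting with all Galois
conjugates of $\beta$, as in \eqref{commute}. When a proper simple subalgebra
of $\fs$ acts irreducibly on $W$, the construction provides none. This is why
the exceptional pieces remain.
\end{aside}

\section{Some examples}

\subsection{Neat abelian varieties}

Let $A$ be simple, neat, and not CM, and suppose that $\End^0(A)$ has degree
$d^2$ over its centre $Z$. The pieces of $A$ have dimension
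$2\dim A/(d[Z:\Q])$. If this number is not in the table \eqref{table}, then
the Tate conjecture holds for all powers of $A$.

\subsection{Abelian varieties with endomorphism ring $\Z$}

\begin{theorem}
Let $A$ have dimension $g$ and $\End(A)=\Z$. The Mumford--Tate conjecture
holds for $A$ unless $2g=d^k$ with $k$ odd and $d$ in the first row of
\eqref{table}.
\end{theorem}

\begin{proof}
The module $V_\C$ is irreducible, and so is the tensor product of the pieces.
As $\mu$ has only two weights, it is noncentral on only one of them. It is
noncentral on every simple ideal of $\fm$ defined over $\Q$, and so $\fm$ is
simple over $\Q$. Thus the pieces are conjugate. Their product is symplectic,
and so they are symplectic and odd in number. Apply Theorem \ref{main}.
\end{proof}

Pink 1998, 5.14, proves the conjecture unless $2g$ is a $k$th power or equals
$\binom{2k}{k}$ for some odd $k>1$. For $g\le2000$ this leaves
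\[
4,\ 10,\ 16,\ 32,\ 64,\ 108,\ 126,\ 256,\ 500,\ 512,\ 864,\ 1024,\ 1372,\ 1716.
\]
Of these, only $10,16,32,126,256,512,1716$ remain. The number of excluded
$g\le x$ drops from the order of $x^{1/3}$ to $O(\log x\log\log x)$.

\subsection{Multiplication by an imaginary quadratic field}

\begin{theorem}\label{unitary}
Suppose that $\End^0(A)$ is imaginary quadratic, that it acts on the tangent
space with multiplicities $n_1,n_2>0$, and that
$\fm_\C=\mathfrak{sl}_{n_1+n_2}$. The conclusions of Theorem \ref{main} hold
unless
\[
\{n_1,n_2\}=\Big\{\tbinom{a-1}{k-1},\tbinom{a-1}{k}\Big\},\ \ 2\le k<a/2,
\qquad\text{or}\qquad n_1=n_2=2^{j},\ \ j\ge3\text{ odd}.
\]
\end{theorem}

\begin{proof}
Let $\ell$ be as in \ref{choice}, and suppose that
$\fg_\ell\ne\fm\otimes\Q_\ell$. The proof of Theorem \ref{main} shows that
$\fg_\ell$ is either $\mathfrak{sl}_a$ acting by $\bigwedge^k$ with
$2\le k<a/2$ (up to duality), or $\mathfrak{so}_{2a}$ acting by a half-spin
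representation with $a\ge5$ odd. By \ref{known}(e), over
$\Q_\ell^{\mathrm{al}}$ it contains a semisimple element with exactly two
eigenvalues, of multiplicities $n_1$ and $n_2$. Such an element is conjugate to
a multiple of the first fundamental coweight (see the tables in Pink 1998,
\S4). Its multiplicities are those displayed.
\end{proof}

\begin{example}\label{trigonal}
Let $A$ be the Jacobian of $y^3=f(x)$, where $f\in\Qal[x]$ is separable of
degree $10$. Then $\dim A=9$, and $Q=\Q(\sqrt{-3})$ acts with multiplicities
$3$ and $6$. Let $B$ be an elliptic curve with complex multiplication by $Q$,
the action being chosen so that $(A\times B^3,Q)$ is of Weil type. Its Weil
classes are algebraic for very general complex $f$, by OpenAI 2026b, Theorem
1.1, which builds on Schoen 1988. By specialization they are algebraic for
every $f$.

Suppose that $A$ is neat and $\End^0(A)=Q$. Theorem \ref{unitary} shows that
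the Hodge and Tate conjectures hold for all $A^r\times B^s$, although
$A\times B^3$ carries exotic classes. Here the list of possible monodromy
algebras includes $\mathfrak{sl}_3\times\mathfrak{sl}_3$, since
$(3,6)=3\cdot(1,2)$, and it is Theorem \ref{key} that excludes it. This
example is the only place where we use the preprints of 2026.
\end{example}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Andr\'e, Y. 1992. Mumford--Tate groups of mixed Hodge structures and the
theorem of the fixed part. \emph{Compositio Math.} 82:1--24.
\item Blasius, D. 1994. A $p$-adic property of Hodge classes on abelian
varieties. In \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 2, 293--308.
\item Bombieri, E. and Pila, J. 1989. The number of integral points on arcs and
ovals. \emph{Duke Math. J.} 59:337--357.
\item Chi, W. 1992. $\ell$-adic and $\lambda$-adic representations associated
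to abelian varieties defined over number fields. \emph{Amer. J. Math.}
114:315--353.
\item Commelin, J. 2019. The Mumford--Tate conjecture for products of abelian
varieties. \emph{Algebr. Geom.} 6:650--677.
\item de Jong, A. J. 1996. Smoothness, semi-stability and alterations.
\emph{Publ. Math. IH\'ES} 83:51--93.
\item Deligne, P. 1979. Vari\'et\'es de Shimura. In \emph{Automorphic forms,
representations and $L$-functions}, Proc. Sympos. Pure Math. 33, Part 2,
247--289.
\item Deligne, P. 1982. Hodge cycles on abelian varieties. In Lecture Notes in
Math. 900, 9--100.
\item Dimitrov, V., Gao, Z., and Habegger, P. 2021. Uniformity in Mordell--Lang
for curves. \emph{Ann. of Math.} 194:237--298.
\item Dvir, Z., Kopparty, S., Saraf, S., and Sudan, M. 2013. Extensions to the
method of multiplicities, with applications to Kakeya sets and mergers.
\emph{SIAM J. Comput.} 42:2305--2328.
\item Ellenberg, J., Lawrence, B., and Venkatesh, A. 2023. Sparsity of integral
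points on moduli spaces of varieties. \emph{Int. Math. Res. Not.}
\item Faltings, G. 1983. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber
Zahlk\"orpern. \emph{Invent. Math.} 73:349--366.
\item Faltings, G. and Chai, C.-L. 1990. \emph{Degeneration of abelian
varieties}. Springer.
\item Faltings, G. and W\"ustholz, G. (eds.) 1984. \emph{Rational points}.
Vieweg.
\item Heath-Brown, D. R. 2002. The density of rational points on curves and
surfaces. \emph{Ann. of Math.} 155:553--595.
\item Koll\'ar, J. 1985. Subadditivity of the Kodaira dimension: fibers of
general type. In \emph{Algebraic geometry, Sendai, 1985}, Adv. Stud. Pure Math.
10, 361--398.
\item Larsen, M. and Pink, R. 1995. Abelian varieties, $\ell$-adic
representations, and $\ell$-independence. \emph{Math. Ann.} 302:561--579.
\item Masser, D. and W\"ustholz, G. 1981. Zero estimates on group varieties I.
\emph{Invent. Math.} 64:489--516.
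\item Milne, J. S. 1999. Lefschetz motives and the Tate conjecture.
\emph{Compositio Math.} 117:45--76.
\item Milne, J. S. 2002. Polarizations and Grothendieck's standard conjectures.
\emph{Ann. of Math.} 155:599--610.
\item Milne, J. S. 2022. The Tate and standard conjectures for certain abelian
varieties. arXiv:2112.12815.
\item OpenAI 2026a. The rational Hodge conjecture for CM abelian varieties.
Preprint, github.com/openai/math.
\item OpenAI 2026b. Abelian covers, Gale correspondences, and the Hodge
conjecture for powers. Preprint, github.com/openai/math.
\item Philippon, P. 1986. Lemmes de z\'eros dans les groupes alg\'ebriques
commutatifs. \emph{Bull. Soc. Math. France} 114:355--383.
\item Pink, R. 1998. $\ell$-adic algebraic monodromy groups, cocharacters, and
the Mumford--Tate conjecture. \emph{J. Reine Angew. Math.} 495:187--237.
\item Schoen, C. 1988. Hodge classes on self-products of a variety with an
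automorphism. \emph{Compositio Math.} 65:3--32.
\item Sen, S. 1973. Lie algebras of Galois groups arising from Hodge--Tate
modules. \emph{Ann. of Math.} 97:160--170.
\item SGA 1. Grothendieck, A. 1971. \emph{Rev\^etements \'etales et groupe
fondamental}. Lecture Notes in Math. 224.
\item Vasiu, A. 2008. Some cases of the Mumford--Tate conjecture and Shimura
varieties. \emph{Indiana Univ. Math. J.} 57:1--75.
\end{list}

\end{document}
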